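# A sharp lower bound for the number of critical points and Neumann domains of Laplace eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed surface, every Laplace eigenfunction with eigenvalue λ has at least c√λ critical points, unless the surface is a torus of revolution or is doubly covered by one. The same bound holds in every smooth bounded planar domain. The order √λ is optimal, and the exception cannot be removed. As a consequence we obtain the optimal lower bound for the number of Neumann domains.

## 1. Introduction

Throughout, M is either a closed connected smooth Riemannian surface, or the closure of a smooth bounded connected planar domain with the Dirichlet or the Neumann condition. The function u is a real eigenfunction, −Δu = λu, with λ > 0.

### Previous results

Yau [Y, Problem 76] asked whether the number of critical points of u grows with λ. For Morse eigenfunctions this amounts to asking whether the number of Neumann domains grows. That number can be bounded below if sufficiently many Neumann domains have spectral position one [Z], [ABBE, §6]. The spectral position is well defined [BCE], but it can be arbitrarily large [BET].

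A *torus of revolution* is a torus with a nonzero Killing field, or equivalently with a metric a(x)(dx²+dy²). Jakobson and Nadirashvili [JN] found such a torus on which the number of critical points stays bounded along a sequence of eigenfunctions. There is no general upper bound [BLS].

The best positive result is due to Gu and Yau [GY]. On every closed orientable surface other than a torus of revolution, they prove that the number of critical points tends to infinity. Their theorem gives no rate and does not treat boundaries.

### New results

**Theorem 1.** Suppose that M is not a torus of revolution or a Klein bottle doubly covered by one. Then there is c = c(M) > 0 such that every eigenfunction has at least c√λ critical points.

This covers every metric on every closed surface of nonzero Euler characteristic, and every smooth bounded planar domain. For example, every spherical harmonic of degree ℓ has at least cℓ critical points, while Re(x+iy)^ℓ has exactly 2ℓ+2 for ℓ ≥ 2.

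In the absence of symmetry we prove more. Put

$$N=N(u)=\sup_{t>0}\#\{\text{components of }\{|u|>t\}\}\ \ge 1 .$$

Each such component contains a local extremum of u, which in the Neumann case may be a critical point on ∂M.

**Theorem 2.** Suppose that M is closed and its orientable cover has no nonzero Killing field, or that M is a planar domain other than a disc or a concentric annulus. Then N(u) ≥ c√λ.

**Corollary 3.** On a closed orientable surface other than a torus of revolution, every Morse eigenfunction has at least c√λ Neumann domains.

Section 6 shows that the order √λ is optimal in all three statements. The constants come from a compactness argument and are not effective.

### Method

Our starting point is shared with [GY]. It consists of an energy identity for |∇u|²+λu², of which Lemma 4 is a level-set version, and the tensor du⊗du − u∇²u. As in [GY], a limit of amplitudes and directions produces a Killing field.

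The compactness in [GY] comes from Sobolev bounds, which are lost once the number of critical points is unbounded. We replace them by approximate conservation laws with error O(N/√λ). These are modelled on the entropies used for the Aviles–Giga functional [DKMO], and they give compactness in the whole range N = o(√λ). Rotationally symmetric surfaces need a second argument, which balances momentum along the crests of u.

## 2. The energy bound

Passing to the orientable cover at most doubles the counts, so assume that M is oriented. Assume also that N < ∞ and that h = λ^{-1/2} is small. Constants C do not depend on u, its normalization, or λ. Put

$$\varepsilon=hN .$$

In an oriented orthonormal frame we write tangent vectors as complex numbers. A section of the line bundle $(TM)^{\otimes l}$ has *weight* l, and conjugation reverses the weight. The operator $D=\nabla_1+i\nabla_2$ raises the weight by one, and $\bar D=\nabla_1-i\nabla_2$ lowers it. The equation Dσ = 0 says that σ is holomorphic. On vector fields,

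$$\bar DV=\operatorname{div}V+i\operatorname{curl}V,\qquad \bar DD-D\bar D=2K,$$

where K is the Gauss curvature.

Define

$$p=h\nabla u,\qquad H=h^2\nabla^2u,\qquad Q=hDp,\qquad P=u^2+|p|^2,$$

$$e=\frac p{|p|},\qquad \zeta=e^2,\qquad \beta=u+Q\bar\zeta,\qquad W=\frac{p^2-uQ}{P}.$$

Almost everywhere on {p = 0} we have ∇p = 0 and hence u = 0, so this set is null. For a plane wave, P is the squared amplitude, β = 0 and W = ζ.

From $h\bar Dp=-u$ and $h\bar DQ=-p+2h^2Kp$ we get

$$hDP=p\beta,\qquad W=\zeta(1-u\beta/P),\qquad \bar D(PW)=-DP-2hKup. \tag{1}$$

Where p ≠ 0, write ∇e = iωe, so that dω = −K dA. Since $2h\nabla_\xi p=\bar\xi Q-\xi u$,

$$\omega(\xi)=\frac{\langle i\xi,\nabla P\rangle}{2|p|^2}. \tag{2}$$

Call t > 0 *regular* if it is a regular value of P and of its restriction to ∂M. By (1), p does not vanish on Γ_t = {P = t}. Orient Γ_t as the boundary of {P ≥ t}, with unit tangent τ. Then ω(τ) = |∇P|/(2|p|²) > 0.

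**Lemma 4.** For regular t we have $\int_{\Gamma_t}\omega\le CN$. For every L,

$$\int_{\{P\le L\}}\big(|\nabla P|^2+h^{-2}|\beta|^2\big)\le C_LN. \tag{3}$$

*Proof.* Let U = {P ≥ t} and E = {u² ≥ t}. The zeros of p in U lie in {u² > t}, and p is transverse to {u² = t}. If M is closed, the Poincaré–Hopf and Stokes theorems give

$$\int_{\Gamma_t}\omega=2\pi\chi(E)-\int_UK .$$

Every component of E has nonempty boundary, so χ(E) ≤ N.

In a planar domain, e is normal or tangent to ∂M, so |ω| = |κ| ds there, where κ is the curvature of ∂M. In the Dirichlet case E avoids ∂M, and the same argument gives the bound 2πN + ∫|κ|.

In the Neumann case, perturb p inside {u² > t}, keeping it tangent to ∂M, so that its zeros are nondegenerate. In Stokes' formula the boundary zeros count with half their index. The resulting total is half the Euler characteristic of the double of E along ∂M, and so is at most N. The same bound follows.

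Finally, integrate in t using the coarea formula and |∇P|²/|p|² = h⁻²|β|². This gives (3). ∎

The next lemma says that points where P is bounded are rarely close to large values of u.

**Lemma 5.** Fix R ≥ 1. If |u(y)| ≥ 6 and B = B(y,Rh) lies in the interior of M, then

$$|B\cap\{P\le4\}|\le C_Rh^2\int_{B\cap\{P\le9\}}|\nabla P|^2 .$$

*Proof.* On B(y,h), the function b = 1 − d(·,y)²/(2h²) satisfies ½ ≤ b ≤ 1 and Δb + λb < 0. By the maximum principle for ±u/b, every circle about y of radius at most h contains a point with |u| ≥ 3.

Thus v = (9−P)₊ vanishes somewhere on each of these circles. Poincaré's inequality on the circles, and then on B, gives $\int_Bv^2\le C_Rh^2\int_B|\nabla v|^2$. ∎

## 3. Approximate conservation laws

Let j ∈ {0,1}. Let Φ be smooth on [0,∞) and constant near 0, with that constant equal to zero if j = 1. Assume that $s^i\Phi^{(i)}(s)=O(1/s)$ at infinity for 0 ≤ i ≤ 2. Define

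$$G=-\frac{s\Phi'+2j\Phi}{4j+2},\qquad F=\Phi+G. \tag{4}$$

**Proposition 6.** Let ψ be a smooth section of weight −(2j+1). If ∂M is nonempty, assume for j = 0 that $\bar\psi$ is tangent to ∂M, and for j = 1 that ψ is supported in a fixed compact subset of the interior. Then

$$\Big|\operatorname{Re}\int_M\big(F(P)\zeta^jD\psi-G(P)\zeta^{j+1}\bar D\psi\big)\Big|\le C\varepsilon\big(\|\psi\|_\infty+\|\nabla\psi\|_2\big). \tag{5}$$

The norms may be taken over {P ∈ supp Φ}.

*Proof.* Decompose Φ′ (if j = 0) or Φ (if j = 1) dyadically. Multiplying u by a constant does not change N, so each piece can be rescaled to have support in [1,4]. The constants below are linear in the C² norm of Φ, and therefore sum over the pieces.

It thus suffices to treat one piece. All the errors will be supported in Ω = {1 ≤ P ≤ 4}, at points where P ∈ supp Φ. By (1) and (3),

$$\|\nabla P\|_{L^2(\Omega)}\le C\sqrt N,\qquad \|W-\zeta\|_{L^2(\Omega)}\le Ch\sqrt N\le C\varepsilon. \tag{6}$$

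*Step 1: a cutoff.* For j = 0 put χ = 1. For j = 1 we work near supp ψ. Let Σ = {|u| ≥ 6} and

$$\chi=\chi_1\big(d(\cdot,\Sigma)/h\big)\,\chi_2(|W|).$$

Here χ₁ = 0 on [0,1] and χ₁ = 1 on [2,∞), while χ₂ is supported in [½,2] and equals 1 near 1.

At distance at least h from Σ, interior elliptic estimates bound $h^i\nabla^iu$ for i ≤ 3. Hence |∇χ| ≤ C/h on Ω. Sum Lemma 5, with R = 3, over a maximal h-separated subset of Σ. Together with (6), this gives

$$|\Omega\cap\{\chi\ne1\}|\le Ch^2N,\qquad\text{and so}\qquad \int_\Omega\big(|\nabla\chi|+|1-\chi||\nabla P|\big)\le C\varepsilon. \tag{7}$$

By (6) and (7), we may replace $F\zeta^j$ and $G\zeta^{j+1}$ in (5) by the Lipschitz sections $\chi F\bar W^{-j}$ and $\chi GW^{j+1}$.

*Step 2: integration by parts.* A boundary term occurs only for j = 0. With ν the outer normal, it is

$$\operatorname{Re}\int_{\partial M}\psi\nu\,(F-GW\bar\nu^2).$$

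Here ψν is imaginary, and $\operatorname{Im}(W\bar\nu^2)=2(p_\nu p_{i\nu}-uH(\nu,i\nu))/P$. This vanishes under the Dirichlet condition. Under the Neumann condition it is O(h), because |H(ν,iν)| = h|κ||p|. So the boundary term is acceptable.

In the interior, (1) gives

$$\bar DW=-(DP+W\bar DP)/P+O(h),$$

and conjugation gives $D\bar W$. These are the only derivatives of W that occur. By (4),

$$B:=F'+\frac{jF+(j+1)G}{s}=G'-\frac{jF+(j+1)G}{s}.$$

Therefore, where χ ≠ 0,

$$D(F\bar W^{-j})-\bar D(GW^{j+1})=B(P)\zeta^j(DP-\zeta\bar DP)+O\big(|W-\zeta||\nabla P|+h\big).$$

By (6) the error has L¹ norm O(ε). By (7) the terms involving ∇χ and 1−χ do too. Moreover,

$$DP-\zeta\bar DP=2ie\langle ie,\nabla P\rangle .$$

*Step 3: the main term.* Put $f=\operatorname{Re}(i\psi e^{2j+1})$. It remains to bound

$$\int_MB(P)f\langle ie,\nabla P\rangle=\int B(t)\int_{\Gamma_t}f\langle e,\tau\rangle\,ds\,dt .$$

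On Γ_t we have |p|² = t − u², so

$$\langle e,\tau\rangle\,ds=h\,d\arcsin(u/\sqrt t).$$

Integrate by parts along Γ_t. There are no endpoint terms, since on ∂M we have u = 0 in the Dirichlet case and f = 0 in the Neumann case.

Since ω(τ) > 0, we have |df(τ)| ≤ |∇ψ| + 3|ψ|ω(τ). By Lemma 4 and (6), the main term is at most

$$Ch\big(\sqrt N\,\|\nabla\psi\|_2+N\|\psi\|_\infty\big).\qquad ∎$$

For ψ supported in the interior, we may drop "Re" in (5) by also testing with iψ.

## 4. Compactness and the proof of Theorem 2

**Proposition 7.** Consider a sequence of eigenfunctions with ε → 0. After normalizing them and passing to a subsequence, there is a vector field Z ≢ 0 such that iZ is Killing and

$$P\to P_0:=1/|Z|,\qquad \zeta\to\zeta_0:=Z^2/|Z|^2\qquad\text{in measure}.$$

If M is closed, it is a sphere or a torus. If M is planar, it is a disc or a concentric annulus, and Z is radial.

This implies Theorem 2, since the failure of that theorem would give such a sequence.

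*Proof. Step 1: a reverse Hölder inequality.* Take j = 0. Choose Φ > 0 with Φ = 1 on [0,1] and 0 ≤ −sΦ′ ≤ 3Φ, with −sΦ′ = 3Φ for s ≥ 2. Then 0 ≤ G ≤ (3/5)F.

The Beurling transform $\partial_z\partial_{\bar z}^{-1}$ is an isometry of L²(ℂ). By interpolation, we can fix q ∈ (1,2) for which its norm on $L^q$ is less than 5/3. We claim that

$$\|F(P)\|_q\le C\big(\|F(P)\|_1+\varepsilon\big). \tag{8}$$

Take an isothermal chart and a cutoff θ supported in it. Since q′ > 2, the $W^{1,q'}$ norm controls the norms on the right of (5). Hence

$$\partial_{\bar z}(\theta F)-\partial_z(\theta G\zeta)=T,\qquad \|T\|_{W^{-1,q}}\le C\big(\varepsilon+\|F(P)\|_1\big).$$

The L¹ term accounts for derivatives of θ and of the metric.

At the boundary, use a conformal chart onto a half-disc. Reflect θF evenly, and reflect θGζ with complex conjugation. The same estimate then holds on the full disc, because for any test function ψ the function $\psi(z)+\overline{\psi(\bar z)}$ is real on the diameter, and so is admissible in (5).

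Now apply the Cauchy transform. It maps compactly supported elements of $W^{-1,q}$ boundedly to $L^q_{\rm loc}$. The Beurling transform of θGζ can be absorbed on the left, because G ≤ (3/5)F. Summing over charts proves (8).

*Step 2: P is rarely small.* Fix a small δ₀ > 0, and normalize u so that

$$|\{P<1\}|\le\delta_0\le|\{P\le1\}| .$$

For 0 < a ≤ 1, Hölder's inequality gives

$$\|F(P/a)\|_1\le\delta_0^{1/q'}\|F(P/a)\|_q+Ca^3 .$$

Apply (8) to u/√a and absorb the first term. Since F is bounded below on [0,2], we obtain

$$|\{P\le2a\}|^{1/q}\le C(a^3+\varepsilon). \tag{9}$$

*Step 3: a holomorphic limit.* Now take j = 1, with Φ = 0 on [0,1] and Φ = s⁻² for s ≥ 2. Then G is supported in [1,2]. Put

$$a=\varepsilon^{1/3},\qquad \sigma=a^{-2}F(P/a)\zeta .$$

We have σ = P⁻²ζ on {P ≥ 2a}, and $|\sigma|\le CP^{-2}1_{\{P\ge a\}}$. Summing (9) over dyadic levels shows that σ is bounded in $L^q$. By (9), and by (5) applied to u/√a,

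$$\|D\sigma\|_{W^{-1,q}_{\rm loc}}\le Ca^{-2}\big(\varepsilon+|\{P\le2a\}|^{1/q}\big)\le C\varepsilon^{1/3}.$$

The operator D is elliptic. Hence a subsequence converges in $L^q_{\rm loc}$ to a holomorphic section σ₀ of weight 2.

Since |σ| ≥ 1 on a set of measure at least δ₀ − o(1), we have σ₀ ≢ 0. Its zeros are therefore isolated. Away from them, write locally σ₀ = Z² with Z holomorphic. Then P → P₀ and ζ → ζ₀ in measure.

*Step 4: the Killing field.* Pass to the limit in (5) with j = 0. Take Φ compactly supported in (0,∞), with Φ(s) = s on the local range of P₀. Using DZ = 0, we get

$$0=DP_0+\bar D(P_0\zeta_0)=iP_0\,\bar Z^{-1}\operatorname{curl}Z .$$

Thus iZ is conformal and divergence free, so it is Killing.

At a zero of σ₀ of order l, the real function $\bar DZ$ is asymptotic to a nonzero multiple of $z^{l/2-1}$. This forces l = 2, so Z extends smoothly across the zero.

If M is closed, then σ₀ has 2χ(M) zeros counted with multiplicity, so M is a sphere or a torus. On the sphere, the sign of Z can be chosen globally by simple connectivity. On the torus, σ₀ is a constant multiple of $\partial_z^{\otimes2}$, so again Z is globally defined.

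If M is planar, then Z = bz + b′ with b real. The boundary term in the limit of (5) gives $\operatorname{Im}(\zeta_0\bar\nu^2)=0$ on ∂M wherever Z ≠ 0. Since Z has at most one zero, on each boundary curve it is everywhere tangent or everywhere normal. The first case is impossible, because the integral curves of Z are straight. In the second case the curve is a circle centred at the zero of Z. ∎

## 5. Rotational symmetry and the proof of Theorem 1

Suppose that some sequence of eigenfunctions has o(h⁻¹) critical points. Then ε → 0. By Proposition 7 and the hypothesis of Theorem 1, M is a sphere of revolution, a disc or an annulus. In polar coordinates,

$$g=dr^2+\rho(r)^2d\phi^2,\qquad P_0=c_0/\rho,$$

and Z is radial. We will derive a contradiction. Subscripts r and φ on p and H refer to the orthonormal polar frame.

### 5.1. Momentum forms

The eigenvalue equation implies that S = Pg − 2p⊗p satisfies (∇₁S)(·,e₂) = (∇₂S)(·,e₁) in any orthonormal frame. Hence, for a vector field V, the one-form S(V,·) has exterior derivative

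$$\big(S(\nabla_1V,e_2)-S(\nabla_2V,e_1)\big)\,dA. \tag{10}$$

For a function f, put $\alpha_f=S(\nabla f,\cdot)$. In the polar frame, with $f_{ij}$ the Hessian of f,

$$d\alpha_f=2\big(f_{12}(p_r^2-p_\phi^2)-(f_{11}-f_{22})p_rp_\phi\big)\,dA. \tag{11}$$

Let R(r) be a primitive of ρ. Its Hessian is ρ′g, so $\alpha_R$ is closed. In fact **$\alpha_R$ is exact**: the sphere and the disc are simply connected, and on an annulus $\alpha_R$ vanishes along the boundary circles. This is the one step that fails on a torus of revolution.

### 5.2. No concentration

**Lemma 8.** The functions P + |H|² are equi-integrable on compact subsets of the interior of M on which Z ≠ 0.

*Proof.* Take a small isothermal disc, written {|z| ≤ 2}, on which P₀ < L/2 for some L and on which the conformal radial field X = z has div X ≥ 1.

We first show that, eventually, no path in {P ≥ L} joins |z| = 1 to |z| = 2. Suppose there is such a path along a subsequence. Then z/|z| has a smooth square root ξ on {P < L} ∩ {1 < |z| < 2}.

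Take j = 0, with Φ = 1 on [0,L/2] and Φ supported in [0,L). Test (5) with ξψ, cut off outside {P ∈ supp Φ}. Since G(P) → 0 in $L^q$ on the disc, we obtain locally

$$D\big(F(P)\,\xi\,\exp(-\tfrac i2\arg z)\big)\to0\quad\text{in }W^{-1,q}.$$

Also F(P) → 1 in measure. So a subsequence of the expression in brackets converges strongly to a holomorphic function of modulus one, which must be constant. The limit of F(P)ξ then gives a continuous branch of $\exp(\tfrac i2\arg z)$ on the annulus. This is impossible.

By (3), we can choose a regular t ∈ [L,2L] for which Γ_t has length at most C√N. Let U be the union of the components of {P ≥ t} that meet {|z| ≤ 1}. Then U lies in {|z| < 2}, and |U| → 0.

For V = iX, the expression (10) equals u² div X dA. Stokes' theorem gives

$$\int_U(u^2-t)\operatorname{div}X=-2h\int_{\partial U}\langle e,iX\rangle\sqrt{t-u^2}\,du .$$

Integrating by parts along ∂U and using Lemma 4 shows that the right side is O(ε). Hence $\int_Uu^2\to0$, and u² is equi-integrable on {|z| ≤ 1}.

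By elliptic estimates, P + |H|² at x is at most C times the average of u² over B(x,h). The lemma follows. ∎

Fix a thin annulus 𝒜 = {r ∈ I} away from the poles and the boundary. Rescale u so that 1 ≤ P₀ ≤ 1.1 on 𝒜. By Lemma 8, $|P-P_0|+|p_\phi|\to0$ in L¹ near 𝒜.

Call x ∈ 𝒜 *typical* if the average of $|P-P_0|+|p_\phi|$ over B(x,50h) is at most the square root of this L¹ norm. The atypical points have area o(1).

From now on, Cᵏ-closeness is measured in normal coordinates rescaled by h. By elliptic compactness, uniformly over typical x, the function u is o(1)-close in C³(B(x,40h)) to a radial plane wave

$$\sqrt{P_0(x)}\,\cos(r/h+\text{const}).$$

Define

$$\mathcal E=|P-P_0|+|p||p_\phi|+|u|\big(|H_{rr}+u|+|H_{r\phi}|\big)+hP .$$

This tends to zero uniformly on typical points. By Lemma 8, $\int_{\mathcal A}\mathcal E\to0$.

### 5.3. Crests

Fix a small η > 0, depending only on 𝒜. Constants in O(η) terms do not depend on η.

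Call x *wavelike* if u is at distance less than η, in C³(B(x,20h)), from a plane wave of wavelength 2πh and amplitude at most 2. This is an open condition. On such a ball, wherever u > ¼, the lower eigenvalue of H is simple. Let ±n be its unit eigenvector. Define the *crest set*

$$\mathcal C=\{x\in\mathcal A:\ x\text{ is wavelike},\ \tfrac12<u(x)<\tfrac32,\ \langle p,n\rangle=0\}.$$

By the implicit function theorem, 𝒞 is a one-dimensional submanifold. Near each of its points it lies on arcs that are O(η)-close in C¹ to the crest lines of a plane wave. Consequently:

- 𝒞 has length at most Ch in each ball of radius h, and total length O(h⁻¹). By Chebyshev's inequality, its atypical part has length o(h⁻¹).
- At typical points, its tangent is within o(1) of the angular direction.
- On 𝒞 we have |p| = O(η), and p is nearly tangent to 𝒞. Thus h|du| ≤ |p| ds ≤ 2h|du| along 𝒞.

In particular, **u is strictly monotone on every arc of 𝒞 that contains no critical point.**

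**Lemma 9.** We have $\int_{\mathcal C}(|du|+|dr|)=o(h^{-1})$. Moreover, there is a set ℬ with length(𝒞∩ℬ) = o(1) that contains B(x,h) for every x in the closure of 𝒞 that is not wavelike.

*Proof.* The bound for dr follows from the first two properties above.

For du, take the integral curve of n through each x ∈ 𝒞, of length ch|p(x)|. These curves are disjoint, because ⟨p,n⟩ is strictly monotone along n near a crest. They sweep out an area of at least $c'h\int_{\mathcal C}|p|\,ds$.

If c is small, then on these curves e makes an angle of at least π/4 with ±n. Since $\beta=u(1-n^2\bar\zeta)+O(\eta)$, we have |β| ≥ ½ there. Now (3) gives $\int_{\mathcal C}|du|\le CN$.

Next, let x lie in the closure of 𝒞, so that P ≤ 4 on B(x,h). Suppose that

$$\int_{B(x,80h)\cap\{P\le9\}}|\nabla P|^2\le\delta .$$

For small δ, Lemma 5 gives |u| < 6 on B(x,30h). As δ and h tend to zero, any rescaled limit of u solves the Helmholtz equation and has P constant on the unit disc. By (2) and analyticity, it is a plane wave. So for a suitable δ = δ(η), the point x is wavelike.

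Let ℬ be the set of points for which the same integral, taken with radius 100h, exceeds δ. By (3) and Fubini's theorem, 𝒞∩ℬ has length at most ChN/δ = o(1). ∎

We need two formulas, valid for f with bounded C² norm. On an arc γ ⊂ 𝒞 along which u is monotone, ∫|p|² ds = O(ηh). Hence

$$\int_\gamma\alpha_f=\int_\gamma u^2\,df+O(\eta h). \tag{12}$$

On any curve J ⊂ 𝒜 with endpoints in 𝒞,

$$\int_J\alpha_f=\int_JP_0\,\partial_\phi f\,d\phi+O\Big(\eta h+\int_J\mathcal E\,ds\Big). \tag{13}$$

To prove (13), note that

$$\alpha_f=P_0\,\partial_\phi f\,d\phi+(u^2-p_r^2)\,\partial_rf\,dr+O(\mathcal E),\qquad h\,d(up_r)=(p_r^2-u^2)\,dr+O(\mathcal E).$$

Integrate the middle term of $\alpha_f$ by parts, and use |p| = O(η) at the endpoints.

### 5.4. Crests rarely turn back

Lift 𝒜 to the strip I × ℝ. Call a typical point y ∈ 𝒞 *returning* if it is the start of a nontrivial arc of 𝒞 with these properties:

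- u is strictly decreasing and at least 0.9 along the arc;
- |φ − φ(y)| ≤ 2π along the arc;
- φ = φ(y) at its end.

**Lemma 10.** The returning points form a subset of 𝒞 of length o(h⁻¹).

*Proof.* The arc leaves y almost in the angular direction. It therefore enters one of the sectors |r − r(y)| < ±(φ − φ(y)), and it must later leave that sector. Let γ be its part up to the first exit point x.

There are four cases, which differ only by signs. We treat the case

$$r(x)-r(y)=\phi(x)-\phi(y)=w>0 .$$

Since y is typical, w ≥ ch. Let J be the diagonal segment from y to x, and let $\Omega_J$ be the region enclosed by J and γ. With ρ₋ = inf ρ ≥ c₀/1.1 on 𝒜, put

$$f=\rho(r)\big(\phi-\phi(y)\big)+\rho_-\big(r-r(y)\big).$$

Then f ≥ 0 on the sector, f(y) = 0 and f(x) ≥ 1.8c₀w. Since u decreases along γ,

$$\int_\gamma u^2df=u(x)^2f(x)-\int_\gamma f\,d(u^2)\ge1.4\,c_0w .$$

On the other hand, $\int_JP_0\,\partial_\phi f\,d\phi=c_0w$.

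The mixed Hessian entry f₁₂ vanishes, so (11) gives $|d\alpha_f|\le C\mathcal E$. Stokes' theorem, (12) and (13) now give, for small η,

$$w\le C\int_J\mathcal E\,ds+C\int_{\Omega_J}\mathcal E\,dA. \tag{14}$$

Fix a diagonal Λ = {r − φ = const}, and consider all the segments J that it contains. Their arcs γ lie on the same side of Λ and do not cross one another. Disjoint segments therefore bound disjoint regions $\Omega_J$, all within a bounded distance of Λ.

By (14) and Vitali's covering lemma, the union of these segments has length at most

$$C\Big(\int_\Lambda\mathcal E+\int_{\mathcal A}\mathcal E\Big).$$

Typical crest points on Λ are h-separated, and each segment has length at least ch. So the number of points y on Λ is at most C/h times this length.

Finally, integrate over the diagonals in one period. They are uniformly transverse to 𝒞 at typical points, and $\int_{\mathcal A}\mathcal E\to0$. The lemma follows. ∎

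### 5.5. Crests cannot spiral

By averaging, choose a meridian, labelled φ = 0, with the following properties:

- ∫ℰ dr = o(1) along it;
- its atypical part has length o(1);
- it contains only o(h⁻¹) points of 𝒞 that are atypical or returning.

Let I′ be the middle third of I. Over I′ the meridian contains at least c/h typical crest points. Typical crest points on the meridian are h-separated.

Cut 𝒜 along this meridian. Consider the components of the cut crest set that start at a typical point over I′, in either direction. Each is an arc of finite length, at least h. By Lemma 9, after discarding o(h⁻¹) arcs, the remaining ones satisfy uniformly

$$\int_\gamma(|du|+|dr|)=o(1),\qquad \operatorname{length}(\gamma\cap\mathcal B)<h. \tag{15}$$

Such an arc cannot end on ∂𝒜, at a point where u is ½ or 3/2, or at a point that is not wavelike. So it ends at a point of 𝒞 on the meridian.

Discard also the arcs whose closure contains a critical point, and those with an atypical or returning endpoint. There are o(h⁻¹) of these. On each remaining arc u is strictly monotone and at least 0.9. Its two ends lie on opposite sides of the cut, since otherwise the end with the larger value of u would be returning.

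We are left with m ≍ h⁻¹ disjoint arcs γ₁,…,γ_m in I × [0,2π]. The arc γᵢ joins (aᵢ,0) to (bᵢ,2π), and we order the arcs so that both aᵢ and bᵢ increase.

All but o(h⁻¹) of the typical crest points over I′ occur both as some aᵢ and as some bᵢ. By (15), only o(h⁻¹) endpoints lie outside I′. Hence, for all but o(h⁻¹) indices j, there are indices j₋ and j₊ with

$$b_{j_-}=a_j,\qquad a_{j_+}=b_j .$$

The arcs $\gamma_{j_-},\gamma_j,\gamma_{j_+}$ are then three successive turns of one crest, and u is strictly monotone along their union. In particular w = |b_j − a_j| is nonzero, so w ≥ h. By separation, |j₊ − j| and |j₋ − j| are at most w/h.

Let Sᵢ be the region between γᵢ and γᵢ₊₁. With line integrals taken along the meridian, put

$$s_i=\int_{S_i}P+\int_{a_i}^{a_{i+1}}P\,dr+\int_{b_i}^{b_{i+1}}P\,dr,\qquad t_i=\int_{a_i}^{a_{i+1}}\mathcal E\,dr,$$

and set s_m = t_m = 0. Then Σsᵢ = O(1) and Σtᵢ = o(1).

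By the discrete Hardy–Littlewood maximal inequality, we can choose j as above so that, on every interval of indices containing j, the average of sᵢ is O(h) and the average of tᵢ is o(h). On the smallest interval containing j₋, j and j₊, we therefore have

$$\sum s_i=O(w),\qquad \sum t_i=o(w). \tag{16}$$

Apply Stokes' theorem to $\alpha_\phi$ on the region between $\gamma_{j_-}$ and $\gamma_{j_+}$. Since $|\alpha_\phi|+|d\alpha_\phi|\le CP$, formulas (12) and (16) give

$$\Big|\int_{\gamma_{j_+}}u^2d\phi-\int_{\gamma_{j_-}}u^2d\phi\Big|\le Cw .$$

On each arc, u² is monotone and 0 ≤ φ ≤ 2π. Integration by parts shows that $\frac1{2\pi}\int_{\gamma_i}u^2d\phi$ lies between the two end values of u². Monotonicity across the three turns then gives

$$\int_{\gamma_j}|d(u^2)|\le Cw .$$

By (15), R varies by o(1) along γ_j. Hence (12) gives

$$\int_{\gamma_j}\alpha_R=u(b_j,0)^2\big(R(b_j)-R(a_j)\big)+o(w)+O(\eta h).$$

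The first term on the right has absolute value at least 0.7c₀w.

But $\alpha_R$ is exact, so its integral along γ_j equals its integral along the meridian from a_j to b_j. By (13) and (16), that integral is O(ηh) + o(w). Since w ≥ h and η is small, this is a contradiction. Theorem 1 is proved. ∎

## 6. Neumann domains and sharpness

*Proof of Corollary 3.* A Neumann domain is a component of the intersection of the unstable manifold of a maximum with the stable manifold of a minimum [BCE]. Every extremum belongs to such a pair, because the separatrices of the saddles have measure zero. So the number of Neumann domains is at least half the number of extrema.

The number of extrema is at least two, and it equals (#Crit(u) + χ(M))/2. Now apply Theorem 1. ∎

**Sharpness.** On (ℝ/2πℤ)², take the metric

$$g=(3+\cos x+\cos y)(dx^2+dy^2).$$

A Killing field on this torus would be holomorphic, hence constant. No nonzero constant field preserves g, so all three results apply.

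Let μ = μ(λ) ∈ [−λ,λ] be the lowest periodic eigenvalue of −d²/dy² − λ cos y, with eigenfunction Y > 0. Consider the operator

$$-\frac{d^2}{dx^2}-V_\lambda,\qquad V_\lambda=\lambda(3+\cos x)-\mu\in[\lambda,5\lambda].$$

For k ≥ 1, its k-th periodic eigenvalue above the lowest is positive at λ = 0 and negative for large λ. It therefore vanishes at some λ_k, and λ_k → ∞. If X is the corresponding solution, then u = X(x)Y(y) is an eigenfunction of g with eigenvalue λ_k.

By Sturm comparison, X has O(√λ_k) zeros. Since V_λ > 0, there is exactly one critical point of X between consecutive zeros, and it is nondegenerate.

The function Y″ = −(μ + λ cos y)Y has at most two zeros per period. By Rolle's theorem, Y has exactly two critical points, both nondegenerate.

Since Y > 0, the critical points of u are the points where X′ = Y′ = 0. Thus u is a Morse function with O(√λ_k) critical points. Each saddle carries four Neumann lines, so u also has O(√λ_k) Neumann domains. The order √λ is therefore optimal in Theorems 1 and 2 and in Corollary 3.
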